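# Near-optimal online selection on matroids: a characterization, and the optimal rate for $k$-fold unions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alon et al. asked which constraints admit prophet inequalities with ratio close to 1. We answer this for matroids: the ratio is close to 1 if and only if the offline correlation gap is close to 1, with bounds independent of the size and the rank. For $k$-fold matroid unions we obtain the optimal ratio $1-O(1/\sqrt k)$, which settles their open problem. We obtain the same optimal ratio in the secretary model, where no ratio tending to 1 was known as a function of $k$ alone. Finally, one sample per distribution suffices for a prophet inequality with ratio $1-O(\sqrt{\log k/k})$.

## 1. Introduction

The $n$ elements of a matroid arrive one at a time and reveal nonnegative values. An algorithm accepts or rejects each on arrival and must keep the accepted set independent. Its *ratio* is its expected value divided by the expected offline optimum.

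- In the **prophet** model, the values are independent with known distributions.
- In the **single-sample** model, the algorithm knows only one independent sample from each distribution.
- In the **secretary** model, the values are arbitrary and the order is uniformly random.

In the first two models the order is adversarial. It may be *fixed* in advance, *adaptive* (chosen using everything revealed so far), or *almighty* (chosen using all values and coins).

For $x$ in the matroid polytope, let $R(x)$ contain each element $e$ independently with probability $x_e$, and call its members *active*. An *$\alpha$-selectable online contention resolution scheme* (OCRS) selects an independent subset of $R(x)$ online, taking each $e$ with probability at least $\alpha x_e$. It yields a prophet inequality with ratio $\alpha$ [11].

The independent sets of the *$k$-fold union* $M^k$ are the unions of $k$ independent sets of $M$. If $M$ is uniform of rank one, then $M^k$ is the $k$-uniform matroid.

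### Previous results

For general matroids the optimal ratios are $1/2$ for prophets [19], $1/2$ with a single sample, and $1/e$ for secretaries. The last two were proved in 2026 [2], following Singla's proof of the matroid secretary conjecture [22].

For $k$-uniform matroids the optimal ratio is $1-\Theta(1/\sqrt k)$ in all three models [3, 7, 14, 18].

Alon, Gravin, Pollner, Rubinstein, Wang, Weinberg and Zhang [1] asked which conditions give prophet inequalities with ratio $1-\varepsilon$. They showed that large girth does not, that $k$-fold unions do, and asked whether the rate for $k$-fold unions can be improved to $1-O(1/\sqrt k)$. Gujjar, Hua, Kleinberg and Qiu [12] studied the secretary version.

| Model, for $M^k$ | Best previous ratio | This paper |
|---|---|---|
| Prophet | $1-O(\sqrt{\log k/k})$ [1] | $1-O(1/\sqrt k)$, optimal |
| Secretary | $1-O(\sqrt{\log n/k})$ [12], or $1/e$ [2] | $1-O(1/\sqrt k)$, optimal |
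| Single sample | $1/2$ [2] | $1-O(\sqrt{\log k/k})$ |

### New results

Let $M$ be a matroid of positive rank, with rank function $r$ and polytope $P$. Define
$$\delta(M)=\sup_{x\in P\setminus\{0\}}\left(1-\frac{\mathbb E\,r(R(x))}{\sum_e x_e}\right).$$
Then $1-\delta(M)$ is the *correlation gap* of $M$ [8, 16]. Its definition involves neither values nor an arrival order.

Let $1-\eta(M)$ be the optimal prophet ratio for $M$ when the order is fixed and known. Let $1-\omega(M)$ be the optimal OCRS selectability against the almighty adversary.

**Theorem 1 (characterization).** For every matroid,
$$\frac{\delta(M)^4}{64}\le\eta(M)\le\omega(M)\le4\sqrt{\delta(M)}.$$

So a sequence of matroids has prophet ratios tending to 1 exactly when its correlation gaps tend to 1, whichever adversary is used.

**Theorem 2 (prophet).** Every $M^k$ has a prophet inequality with ratio $1-O(1/\sqrt k)$ against adaptive orders. For any order known in advance, it has a $(1-O(1/\sqrt k))$-selectable OCRS.

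**Theorem 3 (secretary).** Every $M^k$ has a secretary algorithm with ratio $1-O(1/\sqrt k)$. The algorithm needs only $n$, $k$, comparisons of values, and polynomially many independence queries to $M$ on elements that have arrived.

**Theorem 4 (single sample).** Every $M^k$ has a single-sample prophet inequality with ratio $1-O(\sqrt{\log k/k})$ for every fixed, unknown order.

All implicit constants are absolute, so we assume throughout that $k$ is large. Uniform matroids show that the rates in Theorems 2 and 3 are optimal.

We do not claim that the exponents in Theorem 1 or the logarithm in Theorem 4 are optimal. Unlike the result of [1], Theorem 2 does not cover the almighty adversary. Against that adversary every OCRS loses $\Omega(\sqrt{\log k/k})$, even on uniform matroids [10].

## 2. Preliminaries

Loops can be ignored, so assume $M$ has none. Write $E$ for its ground set and $\operatorname{cl}$ for closure. We identify sets with their indicator vectors and write $u(S)=\sum_{e\in S}u_e$ and $|u|=u(E)$. Thus $P=\{u\ge0:u(S)\le r(S)\text{ for all }S\}$.

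For a capacity $t\ge0$ and a load $u\in\mathbb R_{\ge0}^E$, put
$$\nu_t(u)=\max_{S\subseteq E}\big(u(S)-t\,r(S)\big),\qquad \rho_t(u)=|u|-\nu_t(u).$$
It is standard [21] that $\rho_t(u)=\max\{|y|:y\le u,\ y\in tP\}$ and that a set $A$ has rank $\rho_k(A)$ in $M^k$. In particular, $A$ is independent in $M^k$ if and only if $A\in kP$. We use three facts.

**(F1)** The function $\nu_t$ is convex and nonnegative, and it vanishes exactly on $tP$. Both $\nu_t$ and $\rho_t$ are nondecreasing in $u$. For $t'\le t$ we have $\rho_t\ge\rho_{t'}\ge(t'/t)\rho_t$.

**(F2)** For $z\ge0$, the increment $\rho_t(u+z)-\rho_t(u)$ is nonincreasing in $u$. Indeed, let $u\le u'$, and let $S,S'$ attain $\nu_t(u+z)$ and $\nu_t(u')$. Testing $S\cap S'$ and $S\cup S'$ gives $\nu_t(u)+\nu_t(u'+z)\ge\nu_t(u+z)+\nu_t(u')$.

**(F3)** By submodularity, the sets attaining $\nu_t(u)$ are closed under union. The largest one, $C_t(u)$, is a flat. Define the *slack* of $e$ at capacity $t$ by
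$$s_e(u)=\nu_t(u)-\max_{S\ni e}\big(u(S)-t\,r(S)\big)\in[0,t].$$
It vanishes exactly when $e\in C_t(u)$. For $a\ge0$,
$$\rho_t(u+a1_e)=\rho_t(u)+\min\{a,s_e(u)\}.$$
Taking $a=t$ and using (F2), we see that slacks are nonincreasing in $u$. Hence $C_t(u)$ grows with $u$.

### A chain lemma

As in [11], we split $M$ into minors along a chain $\emptyset=S_0\subseteq\dots\subseteq S_m=E$. Write $E_j=S_j\setminus S_{j-1}$ and $M_j=(M|S_j)/S_{j-1}$. By submodularity, a sum of vectors $u_j\in tP(M_j)$ lies in $tP$. So the layers can be handled separately.

The next lemma chooses the chain to suit a given objective $c$, in the manner of a principal partition.

**Lemma 5.** Let $t>0$, $0<\varepsilon<1$, $y\in(1-\varepsilon)tP$ and $c\in\mathbb R_{>0}^E$. There are a chain of flats and numbers $\lambda_j>0$ such that
$$(y+c/\lambda_j)|_{E_j}\in tP(M_j)\ \text{ for all }j,\qquad \sum_j\lambda_j\,r(S_j)\le\frac{4|c|}{\varepsilon t}.$$

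*Proof.* Put $\mu_j=2^{-j}\mu_0$, $S_j=C_t(y+c/\mu_j)$ and $\lambda_j=\mu_{j-1}$. The $S_j$ increase by (F3). If $\mu_0$ and then $m$ are large enough, $S_0=\emptyset$ and $S_m=E$.

The set $S_{j-1}$ attains $\nu_t(u)$ for $u=y+c/\lambda_j$. Hence $u(U)\le t\,(r(U\cup S_{j-1})-r(S_{j-1}))$ for all $U\subseteq E_j$. This is the first claim.

Let $f(S)=t\,r(S)-y(S)\ge\varepsilon t\,r(S)$, and let $G(\mu)=\max_S(c(S)-\mu f(S))\in[0,|c|]$. Since $S_j$ attains $G(\mu_j)$,
$$G(\mu_{j+1})\ge G(\mu_j)+(\mu_j-\mu_{j+1})f(S_j)=G(\mu_j)+\tfrac14\lambda_jf(S_j).$$
Summing over $j$ gives the second claim. ∎

## 3. The characterization: proof of Theorem 1

Write $\delta=\delta(M)$ and $\mathcal N(x)=|x|-\mathbb E\,r(R(x))$. The function $\mathcal N$ is nonnegative and multilinear. Its partial derivatives are
$$b_e(x)=\Pr[e\in\operatorname{cl}(R(x)\setminus\{e\})],$$
which are nondecreasing in $x$. The inequality $\eta\le\omega$ is the reduction of [11].

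### The upper bound

Fix $x\in P$ and $0<\varepsilon<1$, and put $y=(1-\varepsilon)x$. Given a chain, keep each active element with probability $1-\varepsilon$, and accept kept elements greedily in each $M_j$.

In every order, a kept element $e\in E_j$ is accepted unless the other kept elements of $E_j$ span it in $M_j$. Let $\beta_e$ be the probability that they do.

Given $c>0$, take the chain of Lemma 5 with $t=1$, and put $x_j=(y+c/\lambda_j)|_{E_j}\in P(M_j)$. Adding a basis of $S_{j-1}$ to $x_j$ gives a point $x_j'\in P$ with $|x_j'|\le r(S_j)$ and $\mathcal N_M(x_j')=\mathcal N_{M_j}(x_j)$. Since the partial derivatives are nondecreasing,
$$\sum_{e\in E_j}\frac{c_e}{\lambda_j}\beta_e\le\mathcal N_{M_j}(x_j)\le\delta\,r(S_j).$$
Therefore $\sum_ec_e\beta_e\le(4\delta/\varepsilon)|c|$.

There are finitely many chains, up to repeated sets. By the minimax theorem, some distribution on chains has $\mathbb E\beta_e\le4\delta/\varepsilon$ for every $e$. Drawing the chain from this distribution gives $\omega\le\varepsilon+4\delta/\varepsilon$. Optimizing $\varepsilon$ gives $\omega\le4\sqrt\delta$, a bound that is trivial when $\delta\ge1/4$.

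### The lower bound

We will find elements that are likely to be spanned by a random set $R$, yet together add substantial rank to it. The algorithm must decide on them before it sees $R$.

Assume $\delta>0$ and fix $0<\gamma<\delta$. Choose $x\in P$ with $\mathcal N(x)>\gamma|x|$ and with minimal support $K$. Then $b_e:=b_e(x)>\gamma$ for all $e\in K$, since otherwise we could set $x_e=0$.

Let $R=R(x)$, let $B$ be a basis of $K$, and let $d=|B|\ge|x|$. Let $J=J(R)\subseteq B\setminus R$ extend a basis of $R$ to a basis of $K$. Then
$$\mathbb E|J|=d-\mathbb E\,r(R)\ge\gamma d.$$

Independently of $R$, put each element of $K$ into a set $U$ with probability $\sigma=\gamma^2/8$. Define
$$\hat b_e=\Pr[e\in\operatorname{cl}(R\setminus\{e\})\mid U,\ R\cap U].$$
Let $\sum_Sf_S$ be the orthogonal (Fourier) expansion of the indicator of $e\in\operatorname{cl}(R\setminus\{e\})$ under the product law of $R$. Then $\hat b_e=\sum_{S\subseteq U}f_S$, so
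$$\mathbb E(\hat b_e-b_e)^2=\sum_{S\ne\emptyset}\sigma^{|S|}\,\mathbb Ef_S^2\le\sigma b_e.$$
By Chebyshev's inequality, $\Pr[\hat b_e<\gamma/2]\le4\sigma/b_e\le\gamma/2$.

Let $I=\{e\in(B\cap U)\setminus R:\hat b_e\ge\gamma/2\}$. This set is determined by $(U,R\cap U)$. The event $e\in U$ is independent of $(R,\hat b_e)$, so
$$\mathbb E|I\cap J|\ge\sigma\sum_{e\in B}\big(\Pr[e\in J]-\gamma/2\big)\ge\sigma\gamma d/2.$$
Also $r(R\cup I)-r(R)\ge|I\cap J|$. We can therefore fix an outcome of $(U,R\cap U)$ such that, conditionally on it,
$$g:=\mathbb E[r(R\cup I)-r(R)]\ge\sigma\gamma d/2.$$
From now on we work under this conditioning. The law of $R$ is still a product law, and $R\cap I=\emptyset$.

In our instance, the elements of $I$ arrive first, each with value 1. Every other element has value 2 if it lies in $R$, and 0 otherwise. The expected optimum is $2\,\mathbb E\,r(R)+g\le2d$.

Suppose the algorithm accepts $A\subseteq I$. This choice is independent of $R$. Put $a=\mathbb E[r(R\cup A)-r(R)]$. Then
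$$a\le g,\qquad a\le\sum_{e\in A}(1-\hat b_e)\le(1-\gamma/2)|A|.$$
The algorithm can add at most $r(R\cup A)-|A|$ elements of $R$. Its expected value is thus at most $2\,\mathbb E\,r(R)+2a-|A|$, and its expected loss is at least
$$(g-a)+(|A|-a)\ge(g-a)+\gamma a/2\ge\gamma g/2.$$
Hence $\eta\ge\gamma g/(4d)\ge\gamma^4/64$. Let $\gamma\to\delta$. ∎

## 4. The optimal prophet inequality: proof of Theorem 2

In each layer of the chain we use a barrier potential. It is built from the nested flats $C_t(v)$, which encode the "water levels" of [15].

**Lemma 6.** For all $t\ge0$, $v\ge0$ and $e$, we have $C_{t+1}(v)\subseteq C_{t+1}(v+1_e)\subseteq C_t(v)$.

*Proof.* The first inclusion is (F3). Let $S=C_{t+1}(v+1_e)$ and $C=C_t(v)$, and suppose $S\not\subseteq C$. Since $C$ is a flat,
$$a:=r(S)-r(S\cap C)\ge r(S\cup C)-r(C)\ge1.$$
Comparing $S$ with $S\cap C$ gives $v(S\setminus C)+1\ge(t+1)a$, so $v(S\setminus C)\ge ta$. Then $S\cup C$ also attains $\nu_t(v)$, contradicting the maximality of $C$. ∎

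Let $L=\lceil\sqrt k\rceil$ and $\theta=(1-1/L)(1-L/k)$. We consider rules that declare each arriving element *open* or *closed* before seeing whether it is active. An open active element is accepted with probability $\theta$, and all other elements are rejected.

**Proposition 7.** Let $x\in P(M^k)$ and $c\in\mathbb R_{>0}^E$. There is such a rule that keeps the accepted set independent in $M^k$ and, for every adaptive order, satisfies
$$\sum_ec_e\Pr[e\text{ is closed}]=O(|c|/\sqrt k).$$

*Proof.* Apply Lemma 5 to $y=\theta x$, with $t=k-L$ and $\varepsilon=1/L$. Work in one layer $M_j$, with $\nu$ and $C$ computed in $M_j$, and put $z=c/\lambda_j$.

Let $v$ be the set accepted so far in this layer, plus a reservation $(y_e+z_e)1_e$ for each $e\in E_j$ that has not yet arrived. Define
$$\Psi(v)=\sum_{i=0}^L\frac{\nu_{k-i}(v)}{(i+1)(i+2)},\qquad g_d=\sum_{i=d}^L\frac1{(i+1)(i+2)}=\frac1{d+1}-\frac1{L+2}.$$
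Initially $v\in(k-L)P(M_j)$, so $\Psi(v)=0$. Note that $g_d\ge\frac1{2(d+1)}$ for $d\le L/2$.

**The rule.** When $e$ arrives, first remove its reservation from $v$. Let $d$ be the least $i\in\{0,\dots,L\}$ with $e\in C_{k-i}(v)$, or $L+1$ if there is none. Declare $e$ closed if
$$d\le1,\qquad\text{or}\qquad d\le L/2\ \text{ and }\ y_e>d\,z_e/2.$$
Otherwise declare it open.

By Lemma 6, $e\in C_{k-i}(v)$ for all $d\le i\le L$. By (F3), removing the reservation therefore lowered $\Psi$ by at least $(y_e+z_e)g_d$.

For $i\le d-2$, Lemma 6 gives $e\notin C_{k-i}(v+1_e)$, so $\nu_{k-i}(v+1_e)=\nu_{k-i}(v)$. An open element has $d\ge2$. Accepting it thus preserves $\nu_k(v)=0$, which proves feasibility, and raises $\Psi$ by at most $g_{d-1}$.

If $e$ is open, it is accepted with probability $y_e$. The expected total change of $\Psi$ is then at most
$$y_eg_{d-1}-(y_e+z_e)g_d=\frac{y_e}{d(d+1)}-z_eg_d.$$
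This is at most $4y_e/L^2$ if $d>L/2$, and at most $0$ otherwise.

If $e$ is closed, $\Psi$ falls by at least $\frac{y_e+z_e}{2(d+1)}\ge z_e/4$.

Since $\Psi\ge0$ at the end,
$$\sum_{e\in E_j}z_e\Pr[e\text{ is closed}]\le\frac{16\,y(E_j)}{L^2}\le16\,r(S_j).$$
Multiply by $\lambda_j$ and sum over $j$. By Lemma 5, the total is at most $64L|c|/(k-L)$. ∎

*Proof of Theorem 2.* Let $x_e$ be the probability that $e$ belongs to the offline optimum, so that $x\in P(M^k)$. Call $e$ active if its value $w_e$ lies in its top $x_e$-quantile, randomizing at atoms. Put $c_e=\mathbb E[w_e1_{\{e\text{ active}\}}]$, and discard the elements with $c_e=0$.

The expected optimum is at most $|c|$. The rule of Proposition 7 earns
$$\theta\sum_ec_e\Pr[e\text{ is open}]\ge(1-O(1/\sqrt k))\,|c|.$$

For the OCRS we use duality, as in [8, 20]. For a known order, there are finitely many feasible rules that open each element as a function of the set accepted so far. The rule of Proposition 7 is one of them. By the minimax theorem, some mixture of them closes every element with probability $O(1/\sqrt k)$. ∎

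## 5. Stable prices, and the proof of Theorem 4

Singla's algorithm [22] updates a sample reversibly while protecting earlier acceptances. Stationarity is also used in [5]. To make almost every update succeed, we replace the greedy solution by a randomized one whose law barely changes when an item is added. The stability argument resembles the privacy analysis of set cover in [13].

An *item* is a copy of an element. Items are linearly ordered, with more valuable items first, and a *prefix* is an initial segment of this order. A set of items is identified with its vector of multiplicities on $E$.

The optimum of a set $Z$ in $M^k$ equals $\int_0^\infty\rho_k(Z\cap\{w>a\})\,da$. So, to prove ratio $\alpha$ for an output $A$, it suffices to show that
$$\mathbb E|A\cap H|\ge\alpha\,\mathbb E\rho_k(Z\cap H)\quad\text{for every prefix }H.\tag{1}$$

### The randomized scan

Fix an integer capacity $t$ and $0<\varepsilon\le1/3$. Put
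$$h(s)=(1-\varepsilon)^s,\qquad W=\varepsilon^{-1}\ln(2t/\varepsilon),$$
and assume $W\le t$. Fix also a set $Q$ of *reserved* items.

Given a set $G$ of ordinary items, start with $u=0$ and $T=V=\emptyset$, and scan $G\cup Q$ in order. For an item that is a copy of $e$:

1. If it is reserved, add $1_e$ to $u$.
2. Otherwise, if $e\in\operatorname{cl}(T)$, skip it.
3. Otherwise, with probability $h(s_e(u))$, put it in $T$ and add $t1_e$ to $u$. With the remaining probability, put it in $V$ and add $1_e$ to $u$.

Throughout, $T$ is independent in $M$ and $\operatorname{cl}(T)\subseteq C_t(u)$.

The set $T$ acts as a system of prices: $V=V(G,T)$ consists of the items of $G\setminus T$ not spanned by earlier items of $T$. So $G$ and $T$ determine the whole run. The probability $\pi_G(T)$ of obtaining $T$ is an explicit product.

**Lemma 8.** Let $H$ be a prefix.

(a) In any run of positive probability, if $A\subseteq V$ and $0\le q\le Q\cap H$ as vectors, then $\nu_t(A+q)=\nu_t((A\cap H)+q)$. In particular $V\in tP$.

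(b) Couple the scans of $G$ and $G+a$ by using the same uniform random number for each item. If $a$ is skipped, they produce the same $T$. Conditional on $a$ being put in $V$, they produce the same $T$ with probability at least $1-\varepsilon$.

(c) $(1+\varepsilon)\,\mathbb E|V\cap H|\ge\rho_{t-W}((G\cup Q)\cap H)-|Q\cap H|$.

*Proof.* (a) Slacks are integers and $h(0)=1$, so each item of $V$ raises $\rho_t(u)$ by 1. Add the items of $A\setminus H$ in order to $(A\cap H)+q$. At each step the current vector is at most the load of the scan at that item. By (F2), $\rho_t$ rises by 1, so $\nu_t$ is unchanged.

(b) The first statement is clear. Suppose $a$ is a copy of $e$ and is put in $V$. While the scans agree, their loads are $u$ and $u+1_e$. Let $D(u)=\rho_t(u+1_e)-\rho_t(u)\in\{0,1\}$, which is nonincreasing in $u$. At a later copy of $f$, (F3) gives
$$s_f(u)-s_f(u+1_e)=D(u)-D(u+t1_f)\in\{0,1\}.\tag{2}$$

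Call a step *critical* if the two slacks differ, say $s$ and $s-1$, and the second scan puts the item in $T$. The scans agree until the first critical step. At that step, the first scan also puts the item in $T$ with conditional probability $h(s)/h(s-1)=1-\varepsilon$. If it does, then $D=0$ from that point on, by (2). All later slacks and decisions then agree.

(c) Stop the scan at the end of $H$, and restrict $G$ and $Q$ to $H$. Let $C=C_t(u)$. All items of $G\setminus V$ lie in $C$, and $|T|\le r(C)$. Let $T'$ consist of the items of $T$ whose slack exceeded $W$ when they were scanned. Each item of $T$ raised $\rho_t$ by its slack, so
$$t\,r(C)+(G+Q)(E\setminus C)=\rho_t(u)\le|V|+|Q|+W r(C)+t|T'|.$$
Hence $\rho_{t-W}(G+Q)\le|V|+|Q|+t|T'|$.

For $s>W$ we have $t\,h(s)\le\varepsilon/2\le\varepsilon(1-h(s))$. Summing over the steps gives $t\,\mathbb E|T'|\le\varepsilon\,\mathbb E|V|$. ∎

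### The swap algorithm

Consider the following two-sided game, as in [9, 22]. Each participating element has a pair of items, one of which may be *blank* (absent). The items, their order, $Q$, and the arrival order of the pairs are fixed. In each pair, an independent fair coin makes one item the *sample* and the other *real*. The algorithm initially sees $Q$ and the samples, and the real items arrive online. Let $Z$ be the set of real items.

**Algorithm Swap$(t,\varepsilon,Q)$.** Let $G$ be the set of samples, and draw $T\sim\pi_G$. The set $T$ never changes. When a pair with sample $a$ and real item $b$ arrives:

- If $a\in T$, accept $b$. Call this an *exception*.
- Otherwise let $G'=G-a+b$. With probability $\min\{1,\pi_{G'}(T)/\pi_G(T)\}$, replace $G$ by $G'$. Accept $b$ if the replacement happens and $b\in V(G',T)$.

Blanks are never accepted.

**Lemma 9.** The exceptions are independent in $M$, and there are none if every pair contains a blank. The other accepted items lie in the set $V$ of a scan of positive probability. For every prefix $H$, the accepted set $A$ satisfies
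$$\mathbb E|A\cap H|\ge(1-3\varepsilon)\Big(\mathbb E\rho_{t-W}((Z\cup Q)\cap H)-|Q\cap H|\Big).$$

*Proof.* The statements about exceptions hold because $T$ is an independent set of non-blank samples. We always have $\pi_G(T)>0$. Any other accepted item stays in $G$, and so stays in $V(G,T)$.

Initially $G$ is uniform over the choices of one item per pair, and $T\sim\pi_G$. Each step is a Metropolis step that proposes switching one specified pair. By detailed balance, it preserves this joint law. Just before a pair arrives, its item in $G$ is still its sample.

Fix a pair $\{a,b\}$, and condition on the items $G_0$ of the other pairs just before it arrives. Let $v_a$ and $p_a$ be the probabilities that the scan of $G_0+a$ puts $a$ in $V$ and in $T$, respectively. Both are zero if $a$ is blank. Given $G=G_0+a$, a non-blank $b$ is accepted with probability
$$p_a+\sum_{T:\ b\in V(G_0+b,T)}\min\{\pi_{G_0+a}(T),\pi_{G_0+b}(T)\}.\tag{3}$$

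Couple the scans of $G_0$, $G_0+a$ and $G_0+b$ as in Lemma 8(b), with outputs $T_0,T_a,T_b$. With probability at least $(1-\varepsilon)v_b$, the item $b$ is put in $V$ and $T_b=T_0$. Also $\Pr[T_a\ne T_0]\le p_a+\varepsilon v_a$. The sum in (3) is at least the probability that $b$ is put in $V$ and $T_a=T_b$. So (3) is at least
$$v_b-\varepsilon(v_a+v_b).$$

If both items lie in $H$, the two orientations of the pair sum to at least $(1-2\varepsilon)(v_a+v_b)$.

If only $b$ lies in $H$, then $a$ is blank or comes after $b$, and so $v_a\le v_b$. Indeed, a copy of $e$ is put in $V$ with probability $\mathbb E[1-h(s_e(u))]$, where $u$ is the load of the scan of $G_0$ at its position, and slacks only decrease along that scan. The contribution is thus at least $(1-2\varepsilon)v_b$.

Summing over the pairs gives $\mathbb E|A\cap H|\ge(1-2\varepsilon)\mathbb E|V\cap H|$, where $V$ comes from scanning a uniform configuration. That configuration has the law of $Z$. Now apply Lemma 8(c). ∎

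*Proof of Theorem 4.* Break ties with independent continuous labels. Condition on each element's unordered pair of sample and real value, with their labels. This gives the two-sided game.

Run Swap$(k-1,\sqrt{\ln k/k},\emptyset)$. Together with its exceptions, the output lies in $kP$. Here $W=O(\sqrt{k\ln k})$, so Lemma 9 and (F1) give (1) with $\alpha=1-O(\sqrt{\log k/k})$. ∎

## 6. Deviations on all flats at once

For $\xi\in\mathbb R^E$ and $L>0$, put
$$\Delta_L(\xi)=\max_{F\text{ flat}}\big(\xi(F)-L\,r(F)\big)\ge0.$$
The next lemma has no dependence on $n$ or on the rank. Part (a) adapts the fractional-cover chaining of [4] to flats, in the entropy form of [6].

**Lemma 10.** Let $E=\{1,\dots,n\}$ and let $(\mathcal F_i)$ be a filtration. Let $K\subseteq E$ be *predictable*, meaning that $\{i\in K\}\in\mathcal F_{i-1}$. Let $\xi_i\in[-1,1]$ be $\mathcal F_i$-measurable, and zero for $i\notin K$.

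(a) If $\mathbb E[\xi_i\mid\mathcal F_{i-1}]=0$ for all $i$, then $\mathbb E\Delta_L(\xi)=O(\mathbb E|K|/L)$.

(b) If $\lambda>0$ and $\mathbb E[e^{\lambda\xi_i}\mid\mathcal F_{i-1}]\le1$ for all $i$, then $\mathbb E\Delta_L(\xi)\le\lambda^{-1}e^{-\lambda L}\,\mathbb E|K|$.

*Proof.* For $U\subseteq E$, let $g_i(U)$ be the indicator that $i\in K$ and $i\in\operatorname{cl}(U\cap K\cap\{1,\dots,i\})$. For fixed $U$, it is $\mathcal F_{i-1}$-measurable.

Let $\mu$ be the law of a set containing each element independently with probability $q$. Since $g(U)$ depends only on $U\cap K$, we may regard $\mu$ as a law on subsets of $K$ once the outcome of the process is fixed.

(b) Choose $q$ with $q/(1-q)=e^{-\lambda L}$, and let $\Phi=\sum_U\mu(U)e^{\lambda\langle g(U),\xi\rangle}$. Then $\mathbb E\Phi\le1$.

For a flat $F$, the greedy basis $U$ of $K\cap F$ has $g(U)=K\cap F$ and $\mu(U)\ge e^{-\lambda Lr(F)}(1-q)^{|K|}$. Hence
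$$\lambda\big(\xi(F)-L\,r(F)\big)\le\ln\Phi+e^{-\lambda L}|K|.$$
Maximize over $F$, and use $\mathbb E\ln\Phi\le0$.

(a) If $L<32$, use $\Delta_L(\xi)\le|K|$. Otherwise let $J\ge1$ be the largest integer with $22\cdot2^{J/2}\le L$, and take $q=2^{-J}$. For $0\le j\le J$, define
$$\Phi_j=\sum_{U,U'}\mu(U)\mu(U')\exp\Big(2^{-j/2}\langle g(U)-g(U'),\xi\rangle-2^{-j-1}\|g(U)-g(U')\|_2^2\Big).$$
Hoeffding's lemma, applied step by step, gives $\mathbb E\Phi_j\le1$.

Now fix the outcome of the process and a flat $F$ of rank $d$. We build independent auxiliary sets $U_0,\dots,U_J$, and write $\mathbb E'$ for expectation over them. To build $U_j$, scan $K\cap F$ in order. Each element not spanned by the earlier picks is a *trial*, and is picked with probability $2^{-j}$. Put $U_{J+1}=\emptyset$.

There are at most $d$ picks, so there are at most $2^jd$ trials in expectation. The vector $g(U_j)$ differs from $K\cap F$ only at unpicked trials. Thus $g(U_0)=K\cap F$ and $g(U_{J+1})=0$. The differences $D_j=g(U_j)-g(U_{j+1})$ satisfy
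$$\mathbb E'\|D_j\|_2^2\le3\cdot2^jd\quad(j<J),\qquad \|D_J\|_2^2\le|K|.$$

For $j\le J$ we have $\Pr[U_j=U]\le2^{-j|U|}$, while $\mu(U)\ge q^{|U|}(1-q)^{|K|}$. So the law of $(U_j,U_{j+1})$ has relative entropy at most $2(J-j)d+4q|K|$ with respect to $\mu\otimes\mu$.

The entropy inequality $\mathbb E_\pi\phi\le\mathrm{KL}(\pi\|\pi_0)+\ln\mathbb E_{\pi_0}e^\phi$ now gives
$$\mathbb E'\langle D_j,\xi\rangle\le2^{j/2}\big(2(J-j)d+4q|K|+\ln\Phi_j\big)+\tfrac12\,2^{-j/2}\,\mathbb E'\|D_j\|_2^2.$$
The left sides sum to $\xi(F)$. Summing the geometric series on the right,
$$\xi(F)\le22\cdot2^{J/2}d+15\cdot2^{-J/2}|K|+\sum_{j=0}^J2^{j/2}\ln\Phi_j.$$
The first term is at most $Ld$, and the second is $O(|K|/L)$. The last does not depend on $F$ and has expectation at most zero. ∎

## 7. The optimal secretary algorithm: proof of Theorem 3

Swap loses an $O(\varepsilon)$ fraction of the items and wastes capacity $\varepsilon^{-1}\ln(2t/\varepsilon)$. Balancing these two losses costs a logarithm. We avoid it by using two phases.

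The first phase is long and uses a small $\varepsilon$. Its wasted capacity is harmless, because some of the elements have not yet arrived. The second phase is short, so it can afford a large $\varepsilon$, and it fills the remaining capacity. Reserved items stop the first phase from spending, on much less valuable elements, the room that the second phase needs.

**Proposition 11.** Let $\kappa$ be a sufficiently large integer and $L=\lceil\sqrt\kappa\rceil$. Let $D\subseteq E$ be ordered by value. Independently, each element of $D$ is placed uniformly in one of three sets $X,Y,Z$ and gets a uniform time in $[0,1]$. The algorithm initially sees $X$ and $Y$ with their times, and the elements of $Z$ arrive at their times.

There is an online algorithm whose output $A\subseteq Z$ lies in $(\kappa+4L)P$ and satisfies, for every prefix $H$ of $D$,
$$\mathbb E|A\cap H|\ge(1-O(1/L))\,\mathbb E\rho_\kappa(X\cap H).$$

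*Proof.* Put $\tau=\kappa^{-1/4}$. Let $X_{<e}$ be the set of elements of $X$ that precede $e$ in value order. Define the *candidates*
$$K=\{e\in D:e\notin C_\kappa(X_{<e})\}.$$
Then $B=K\cap X=\{b_1,b_2,\dots\}$, listed in value order, is the greedy basis of $X$ in $M^\kappa$. So $B\in\kappa P$ and $|B\cap H|=\rho_\kappa(X\cap H)$.

Let $Z_1$ and $Z_2$ consist of the elements of $K\cap Z$ with time at most $1-\tau$ and greater than $1-\tau$, respectively.

**The algorithm.** Pair each $e\in K\setminus X$ with a blank. The item $e$ is the sample if $e\in Y$ and is real if $e\in Z$. Process the pairs at their times, simulating the arrivals of blanks as in [22].

1. Up to time $1-\tau$, run Swap$(\kappa+2L,\,1/L,\,Q)$. Here $Q$ contains a copy of $b_i$, placed immediately after $b_{i\kappa}$, for each $i$ with $i\kappa\le|B|$. Call the output $A_1$.
2. On the remaining pairs, run Swap$(\kappa+4L,\,\tau,\,A_1)$, with the reserved items $A_1$ placed before all others. Call the output $A_2$.

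Given $X$ and all the times, each phase is a two-sided game. The coins of the second game are independent of $A_1$. So Lemma 9 applies conditionally to each phase.

For large $\kappa$, the waste parameters of the two phases satisfy $W_1\le\tau\kappa$ and $W_2\le L$. There are no exceptions. Lemma 8(a) gives $\nu_{\kappa+4L}(A_1+A_2)=\nu_{\kappa+4L}(A_1)=0$, so $A=A_1\cup A_2$ is feasible.

**Three deviation bounds.** Fix $H$. Put $m=|B\cap H|$ and $N=\mathbb Em$. Let $H^+$ consist of the elements after $H$ that are preceded by fewer than $\kappa m$ elements of $B$.

Reveal the labels and times in value order, as in the sampling lemma of [17]. Then $K$ and $H^+$ are predictable. Given the past, a candidate lies in $B$, $Z_1$, $Z_2$ with probabilities $\frac13$, $\frac{1-\tau}3$, $\frac\tau3$. Therefore
$$\mathbb E|Z_1\cap H|=(1-\tau)N,\qquad \mathbb E|Z_2\cap H|=\tau N,$$
$$\mathbb E|K\cap H|=3N,\qquad \mathbb E|K\cap H^+|=3\,\mathbb E|B\cap H^+|\le3\kappa N.$$
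Define
$$d_1=\Delta_L\big((Z_1-(1-\tau)B)|_H\big),\qquad d_2=\Delta_L\big((Z_2-\tau B)|_H\big),\qquad d_3=\Delta_L\big((Z_1-B)|_{H^+}\big).$$
By Lemma 10(a), $\mathbb Ed_1$ and $\mathbb Ed_2$ are $O(N/L)$.

For $d_3$, take $\lambda=-\ln(1-\tau)\ge\tau$. Then $(1-\tau)(e^\lambda-1)+(e^{-\lambda}-1)=0$, so Lemma 10(b) applies. Since $\tau L\ge\kappa^{1/4}$,
$$\mathbb Ed_3\le3\kappa\,\tau^{-1}e^{-\tau L}N=O(N/L).$$

**The first phase.** For every flat $F$,
$$|Z_1\cap H\cap F|\le((1-\tau)\kappa+L)\,r(F)+d_1.$$
Since $W_1\le\tau\kappa$, it follows that $\rho_{\kappa+2L-W_1}(Z_1\cap H)\ge|Z_1\cap H|-d_1$. At most $m/\kappa$ reserved items are placed within $H$. Lemma 9 therefore gives
$$\mathbb E|A_1\cap H|\ge(1-\tau)N-O(N/L).\tag{4}$$

**The room left for the second phase.** We claim that
$$\nu_{\kappa+2L}\big(A_1+\tau(B\cap H)\big)\le d_1+d_3.\tag{5}$$
Every element beyond $H\cup H^+$ is preceded by reserved copies of all of $b_1,\dots,b_m$. By Lemma 8(a), deleting such elements from $A_1$ does not change the left side of (5).

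What remains of $A_1$ lies in $Z_1\cap(H\cup H^+)$. For every flat $F$,
$$\begin{aligned}
Z_1(F\cap H)+Z_1(F\cap H^+)+\tau B(F\cap H)&\le B(F)+2L\,r(F)+d_1+d_3\\
&\le(\kappa+2L)\,r(F)+d_1+d_3.
\end{aligned}$$
This proves (5).

**The second phase.** For every flat $F$, we have $Z_2(F\cap H)\le\tau B(F\cap H)+L\,r(F)+d_2$. Together with (5), this gives
$$\nu_{\kappa+3L}\big(A_1+(Z_2\cap H)\big)\le d_1+d_2+d_3.$$
Since $W_2\le L$ and $\tau^2=O(1/L)$, Lemma 9 gives
$$\mathbb E|A_2\cap H|\ge(1-3\tau)\big(\tau N-\mathbb E[d_1+d_2+d_3]\big)\ge\tau N-O(N/L).$$
Adding (4) proves the proposition. ∎

*Proof of Theorem 3.* We use geometrically growing epochs, following [18]. Break ties in value by a fixed order. Draw $n$ independent uniform times in $[0,1]$, sort them, and assign them to the successive arrivals. The elements then have independent uniform times.

For $i\ge0$, let $p_i=\frac13(\frac23)^i$, so that $\sum_ip_i=1$. In epoch $i$, let $X,Y,Z$ be the sets of arrivals in
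$$(0,p_i],\qquad(p_i,2p_i],\qquad(2p_i,3p_i],$$
with each interval rescaled to $[0,1]$. The intervals $(2p_i,3p_i]$ partition $(0,1]$. Conditional on $D=X\cup Y\cup Z$, this is the setting of Proposition 11.

If $p_ik$ is below a sufficiently large absolute constant, accept nothing in epoch $i$. Otherwise run Proposition 11 with the largest integer $\kappa_i$ such that $\kappa_i+4\lceil\sqrt{\kappa_i}\rceil\le p_ik$. The output of epoch $i$ lies in $p_ikP$. The total output $A$ thus lies in $kP$ and is independent in $M^k$.

Fix a prefix $H$ of $E$, and let $I$ be a basis of $H$ in $M^k$. Consider an epoch that is run, and write $p=p_i$ and $\ell=\sqrt{pk}$. Let $X'$ be an independent copy of $X$. Since $pI\in pkP$ and $\Delta_\ell$ is convex,
$$\mathbb E\nu_{pk+\ell}(X\cap I)\le\mathbb E\Delta_\ell\big((X\cap I)-pI\big)\le\mathbb E\Delta_\ell\big((X-X')|_I\big)=O(p|I|/\ell).$$
The last step is Lemma 10(a), applied conditionally on $(X\triangle X')\cap I$. On that set the coordinates are independent fair signs, and its expected size is at most $2p|I|$.

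Since $\kappa_i/(pk+\ell)=1-O(1/\ell)$, (F1) gives $\mathbb E\rho_{\kappa_i}(X\cap H)\ge(1-O(1/\ell))\,p|I|$. By Proposition 11, the expected number of elements of $H$ accepted in epoch $i$ is at least
$$\big(p_i-O(\sqrt{p_i/k})\big)\,\rho_k(H).$$
With a large enough implicit constant, this bound is nonpositive for the skipped epochs, so it holds for them too. Since $\sum_i\sqrt{p_i}<\infty$,
$$\mathbb E|A\cap H|\ge(1-O(1/\sqrt k))\,\rho_k(H).$$
This is (1), with all of $E$ as the input set.

Finally, the algorithm uses values only through comparisons. We may assume $k\le n$, since otherwise every element can be accepted. The algorithm then computes polynomially many closure tests and slacks. Each slack is obtained by submodular minimization over elements that have already arrived. ∎
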